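\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\bH}{\mathbf H}
\newcommand{\wG}{\widetilde\Gamma}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\Hom}{Hom}
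\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title[Variation of the Uhlenbeck compactifications]{Variation of the Uhlenbeck Compactifications\\ in Any Rank and Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For rank two bundles on surfaces with $p_g=q=0$, Hu and Li found canonical maps from the Uhlenbeck compactification of a chamber to that of a wall. We prove that such morphisms exist in every rank, on every smooth complex projective variety, and for all real polarizations, irrational walls included. We then show that they come from a variation of geometric invariant theory quotients. Over any compact set of polarizations, all the Uhlenbeck spaces are quotients of one affine variety by a torus whose dimension is the Picard number. In particular, each wall is crossed by a single Thaddeus flip.
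\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth connected complex projective variety of dimension $n\ge2$. The moduli space of slope stable bundles on $X$ has two classical compactifications, named after Gieseker and Uhlenbeck, and both change with the polarization. On a surface the changes occur along a locally finite system of walls \cite{Q}. The Gieseker spaces on the two sides of a wall are linked by a chain of flips through auxiliary moduli spaces \cite{EG,FQ,MW}. Hu and W.-P.~Li \cite{HL} discovered that the Uhlenbeck spaces behave better: there is an everywhere defined algebraic map from the space of a chamber to the space of an adjacent wall. They worked in rank two with $c_1=0$ and $p_g=q=0$, and assumed that the Gieseker spaces are normal and have the same general member.

On surfaces, algebraic Uhlenbeck spaces are now available in every rank \cite{Li,LP,HuL}. They have also been realized as Bridgeland moduli spaces \cite{Ta}, recently for real polarizations \cite{NTT}. In higher dimension a wall may contain no rational ample class \cite{S}, and this obstacle to extending \cite{HL} is discussed in \cite[\S1.2]{GRT1}. Greb and Toma \cite{GT} made the walls rational by passing to curve classes, and attached a projective moduli space to each tuple $(H_1,\dots,H_{n-1})$ of ample divisors. Their construction uses the tuple itself and describes the points of the space only in part. For an integral ample class, Greb, Sibley, Toma and Wentworth \cite{GSTW} gave a complex structure to the gauge theoretic compactification of Tian \cite{Ti}. To our knowledge, no wall-crossing morphisms among these spaces have been constructed for $n\ge3$.

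Our result is the following. A \emph{polarization} is a class $\alpha=h_1\cdots h_{n-1}$ in $N_1(X)_\R$, where the $h_i$ are real ample classes. Fix a type $v=(r,\Lambda,c_2)$, consisting of a rank, a determinant and a class $c_2\in H^4(X,\Q)$. The \emph{Uhlenbeck space} $\cU_\alpha$ is the set of pairs $(F,Z)$, where $F$ is an $\alpha$-polystable reflexive sheaf of rank $r$ and determinant $\Lambda$, taken up to isomorphism, and $Z$ is an effective cycle of codimension two with $c_2(F)+[Z]=c_2$. For $\alpha=h^{n-1}$ these are the ideal Hermitian--Yang--Mills connections \cite{BS,GSTW}. Write $\alpha\preceq\alpha_0$ if every $\alpha$-semistable sheaf of type $v$ is $\alpha_0$-semistable. This holds for all $\alpha$ near a given $\alpha_0$.

\begin{mainthm}
Let $X$ and $v$ be arbitrary.
\begin{enumerate}
\item[(i)] Every $\cU_\alpha$ is canonically a seminormal projective variety. Whenever $\alpha\preceq\alpha_0$, passing to Jordan--H\"older factors defines a morphism $\varphi\colon\cU_\alpha\to\cU_{\alpha_0}$.
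\item[(ii)] Let $K$ be a compact set of polarizations. There is an affine variety $Y$, with an action of a torus $T$ whose space of real characters is $N_1(X)_\R$, such that
$$\cU_\alpha=Y^{ss}(\alpha)\git T\qquad\text{for all }\alpha\in K.$$
For $\alpha,\alpha_0\in K$ we have $\alpha\preceq\alpha_0$ if and only if $Y^{ss}(\alpha)\subset Y^{ss}(\alpha_0)$, and then $\varphi$ is induced by the inclusion.
\end{enumerate}
\end{mainthm}

So if $\alpha_0$ lies on a wall and $\alpha_\pm$ lie on its two sides, there is a commutative diagram
$$\begin{matrix}
Y^{ss}(\alpha_+)&\subset&Y^{ss}(\alpha_0)&\supset&Y^{ss}(\alpha_-)\\
\big\downarrow&&\big\downarrow&&\big\downarrow\\
\cU_{\alpha_+}&\longrightarrow&\cU_{\alpha_0}&\longleftarrow&\cU_{\alpha_-}.
\end{matrix}$$
Its bottom row is one Thaddeus flip for the group $\C^*$. Theorem~\ref{t:main} also determines the orbits in $Y$ and their stabilizers, and relates $\varphi$ to the Gieseker spaces. Hu and Li stressed the differences between their problem and the variation of quotients studied in \cite{DH}. Part (ii) shows that, for Uhlenbeck spaces, these differences disappear on compact sets of polarizations. It appears to be new even for rank two on surfaces. Compactness cannot be dropped (Remark~\ref{r:sharp}). For Gieseker spaces, a master space of a different kind was built from quiver representations in \cite{GRT2}.

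Several ideas in the proof are borrowed. Sections are produced by restriction to curves, as in \cite{D,Li,LP,GT}. The chamber structure and the proof of boundedness by wall-crossing follow \cite{GT,GRT1}. To show that two sheaves are not separated we restrict to a surface, as in \cite{GSTW}, and use punctual Quot schemes, as in \cite{Li,HuL}. Torus quotients of multigraded rings go back to \cite{Th,HK}. The additional ingredient is one multigraded ring of sections which serves all polarizations. Its elements are defined on all torsion free sheaves, semistable or not, and see only the double dual and the codimension two cycle. We obtain them as coefficients of theta functions on curves defined over a transcendental extension of $\C$.

For $n\ge3$ we do not treat K\"ahler classes outside $N^1(X)_\R$, nor movable curve classes that are not products of ample classes. The topology of $\cU_\alpha$ is compared with Uhlenbeck convergence only for integral ample classes (Remark~\ref{r:gauge}).

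\section{Background materials}

A variety is a reduced separated scheme of finite type over $\C$, possibly reducible or empty. We write $N^1$ and $N_1$ for the real spaces of divisor and curve classes, $\Amp\subset N^1$ for the ample cone, and $\cP\subset N_1$ for the set of polarizations. For a subsheaf $E'$ of a torsion free sheaf $E$ put
$$\xi(E')=\rank(E)\,c_1(E')-\rank(E')\,c_1(E)\in N^1 .$$
The discriminant of $E$ is $\Delta(E)=2\rank(E)c_2(E)-(\rank(E)-1)c_1(E)^2$.

\begin{defn}
$E$ is $\alpha$-\emph{semistable} ($\alpha$-\emph{stable}) if $\xi(E')\cdot\alpha\le0$ ($<0$) for all saturated subsheaves $0\ne E'\subsetneq E$. It is $\alpha$-\emph{polystable} if it is $\alpha$-semistable and a direct sum of $\alpha$-stable sheaves. A \emph{Jordan--H\"older filtration} is a filtration by saturated subsheaves which is maximal among those whose graded sheaf $\gr E$ is $\alpha$-semistable.
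\end{defn}

A sheaf has \emph{type $v$} if it is torsion free with rank $r$, determinant $\Lambda$ and second Chern class $c_2$. The higher Chern classes are not fixed. Let $Z(E)$ be the codimension two part of the cycle of $E^{**}/E$, and put $\widehat E=(E^{**},Z(E))$. Then $c_2(E)=c_2(E^{**})+[Z(E)]$. Every pair $(F,Z)$, with $F$ reflexive and $Z$ effective, is of the form $\widehat E$. Indeed, write $Z=\Sigma_1+\dots+\Sigma_l$ with the $\Sigma_i$ integral, choose nonzero maps to $\cO_{\Sigma_i}(m)$ for $m\gg0$, and put
\begin{equation}\label{e:realize}
E_0=F,\qquad E_i=\ker\bigl(E_{i-1}\to\cO_{\Sigma_i}(m)\bigr),\qquad E=E_l .
\end{equation}

For an $\alpha$-semistable sheaf $E$ of type $v$, let $u_\alpha(E)=\widehat{\gr E}\in\cU_\alpha$. That this is independent of the Jordan--H\"older filtration will be reproved in \S\ref{s:space}. Saturated subsheaves of $E$ correspond to those of $E^{**}$. Hence, if $\widehat E=(F,Z)$, then
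\begin{equation}\label{e:u}
u_\alpha(E)=\bigl((\gr F)^{**},\,Z+Z(\gr F)\bigr).
\end{equation}
In particular $u_\alpha(E)=\widehat E$ if $F$ is polystable, so $u_\alpha$ is onto. If $\alpha\preceq\alpha_0$, a Jordan--H\"older filtration of $E$ for $\alpha$ can be refined to one for $\alpha_0$. If also $\alpha_0\preceq\alpha$, we call the two polarizations \emph{equivalent}. In that case $\cU_\alpha=\cU_{\alpha_0}$ and $u_\alpha=u_{\alpha_0}$.

We collect the results that we quote. They hold over any algebraically closed field containing $\C$, and stability is preserved by extensions of such fields.

\begin{thm}\label{t:quoted}
Let $H,H_1,\dots,H_{n-1}$ be ample divisors.
\begin{enumerate}
\item[(a)] \cite{DN} For real ample classes $h_i$, the form $xy\,h_1\cdots h_{n-2}$ on $N^1$ is nondegenerate and has exactly one positive eigenvalue.
\item[(b)] \cite[Theorem 3.2]{La} If $E$ is $H_1\cdots H_{n-1}$-semistable, then $\Delta(E)H_1\cdots H_{n-2}\ge0$.
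\item[(c)] \cite[Theorem 5.2]{La} Let $E$ be $H_1\cdots H_{n-1}$-stable, and let $D\in|mH_1|$ be smooth with $E|_D$ torsion free. Then $E|_D$ is $H_2\cdots H_{n-1}$-stable, provided $m$ exceeds a bound depending only on the $H_i$, on $\rank E$ and on $\Delta(E)H_2\cdots H_{n-1}$.
\item[(d)] \cite{Ma}, \cite[Theorem 4.4]{La} Reflexive sheaves with fixed rank and $c_1$, and with $c_2H^{n-2}$ and the maximal $H^{n-1}$-slope of a subsheaf bounded above, form a bounded family.
\item[(e)] \cite{EL} On a smooth surface, the quotients of a vector bundle which have given length and are supported at a given point form a connected projective scheme.
\item[(f)] \cite{F}, \cite[Corollary 7.15]{ACK} Let $M$ be the moduli space of semistable bundles $V$ of rank $r$ and fixed determinant on a smooth projective curve. There are bundles $G_0,\dots,G_N$ of equal rank and determinant, with $\chi(V\otimes G_i)=0$, whose theta functions embed $M$ in $\PP^N$.
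\end{enumerate}
\end{thm}

The theta function of $G$ is the canonical section of $\det R\Gamma(V\otimes G)^{-1}$. It is nonzero exactly when $V\otimes G$ has no cohomology, which forces $V$ to be semistable. The identifications among the line bundles in (f) are unique up to constants, since $M$ is connected and projective. Replacing the $G_i$ by all direct sums of $r$ of them, we shall assume that their rank is divisible by $r$.

A variety is \emph{seminormal} if every finite bijective morphism from a variety onto it is an isomorphism. Seminormalization is functorial and is a homeomorphism \cite[I.7.2]{Ko}. Seminormality passes to open subsets, to products with smooth varieties and to good quotients.

\begin{lem}\label{l:criterion}
Let $f\colon V\to M$ be a map with constructible graph between the sets of closed points of two varieties, with $V$ seminormal. Suppose that for every morphism $B\to V$ from a smooth connected curve, $f$ becomes a morphism on some finite cover of $B$. Then $f$ is a morphism.
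\end{lem}
\begin{proof}
Let $\overline M$ be a compactification of $M$. A point of the closure of the graph in $V\times\overline M$ is a limit along a curve in the graph, so by hypothesis it lies in the graph. Thus the graph is closed. It is proper and bijective over $V$, hence isomorphic to $V$.
\end{proof}

\section{Walls and chambers}\label{s:walls}

In this section $\Omega$ denotes a product of $n-2$ integral ample classes.

\begin{lem}\label{l:cones}
$\cP$ is the union of the open convex cones $\Omega\cdot\Amp$. Every rational polarization is a product of rational ample classes.
\end{lem}
\begin{proof}
Let $\alpha=h_1\cdots h_{n-1}$. By Theorem~\ref{t:quoted}(a), multiplication by $h_1\cdots h_{n-2}$ is an isomorphism $N^1\to N_1$. Replace $h_1,\dots,h_{n-2}$ by nearby rational classes and solve for the last factor. It stays ample, and it is rational if $\alpha$ is.
\end{proof}

\begin{lem}\label{l:finite}
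Let $E$ be torsion free and $K\subset\cP$ compact. Only finitely many classes $\xi(E')$, $E'\subset E$, are nonnegative at some point of $K$. Hence stability of $E$ is open in the polarization, and semistability is locally given by finitely many rational linear inequalities.
\end{lem}
\begin{proof}
Effective divisors $D$ are nonnegative on the open set $\cP$. So there is $c>0$ with $D\cdot\alpha\ge c\|D\|$ for all such $D$ and all $\alpha\in K$. Embed $E$ in $\cO(H)^{\oplus N}$ for some divisor $H$. Then $\rank(E')H-c_1(E')$ is an integral effective class, and $\xi(E')\cdot\alpha\ge0$ bounds its degree on $\alpha$.
\end{proof}

A sheaf $E$ which is semistable at a point of $\Omega\cdot\Amp$ is therefore semistable at a rational point of this cone, and $\Delta(E)\Omega\ge0$.

\begin{lem}\label{l:walls}
Given a compact set $\Pi\subset\Omega\cdot\Amp$ and a number $d$, there is a finite set $\Xi$ of integral classes in $N^1$ with the following property. Let $E$ be semistable for some $\gamma\in\Pi$, with $\rank E\le r$ and $\Delta(E)\Omega\le d$. Let $0\ne E'\subsetneq E$ be saturated with $\xi(E')\cdot\gamma=0$. Then $\xi(E')\in\Xi$, and $E'$ and $E''=E/E'$ are $\gamma$-semistable with $\Delta\cdot\Omega\le d$.
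\end{lem}
\begin{proof}
The semistability of $E'$ and $E''$ is clear. With $\xi=\xi(E')$ we have
$$\frac{\Delta(E)\Omega}{\rank E}=\frac{\Delta(E')\Omega}{\rank E'}+\frac{\Delta(E'')\Omega}{\rank E''}+\frac{-\xi^2\Omega}{\rank E\,\rank E'\,\rank E''}.$$
By Theorem~\ref{t:quoted}(a) and compactness, $-\xi^2\Omega\ge c\|\xi\|^2$ with $c>0$ depending only on $\Omega$ and $\Pi$. So all three terms on the right are nonnegative, and the bounds follow.
\end{proof}

\begin{prop}\label{p:cells}
Every compact set $K\subset\cP$ has a neighbourhood which is a finite union of \emph{cells} with the following properties. Each cell is the relative interior of a rational polytope contained in $\cP$, and the relative interiors of its faces are cells. If $\alpha$ lies in a cell and $\beta$ lies in its closure, then $\alpha\preceq\beta$.

In particular, every polarization is equivalent to a rational one, and $\alpha\preceq\alpha_0$ for all $\alpha$ near a given $\alpha_0$.
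\end{prop}
\begin{proof}
Cover $K$ by the interiors of finitely many rational simplices $\Pi$, each inside some $\Omega\cdot\Amp$. Subdivide $\Pi$ by the hyperplanes $\xi^\perp$, $\xi\in\Xi\setminus\{0\}$, where $d$ is the value of $\Delta\cdot\Omega$ in type $v$. The cells are the open faces of these subdivisions. Cells from different simplices may overlap.

Suppose that $E$ has type $v$ and is $\alpha$-semistable but not $\beta$-semistable. By Lemma~\ref{l:finite}, there is a last point $\gamma$ of the segment $[\alpha,\beta]$ at which $E$ is semistable, and a saturated subsheaf with $\xi\cdot\gamma=0<\xi\cdot\beta$. Then $\xi\in\Xi$, so $\xi$ has constant sign on the cell of $\alpha$. Since $\xi\cdot\alpha\le0$, we get $\xi\cdot\beta\le0$, a contradiction.
\end{proof}

\begin{prop}\label{p:bounded}
Let $\alpha$ be rational. The sheaves $F$ occurring in $\cU_\alpha$ form a bounded family, and so do their stable summands. There is a bounded family of sheaves $E$ of type $v$ such that every point of $\cU_\alpha$ is one of the pairs $\widehat E$.
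\end{prop}
\begin{proof}
Fix a segment $[\gamma,\gamma']\subset\Omega\cdot\Amp$ and a number $d$. Let $E$ have rank at most $r$ and $\Delta(E)\Omega\le d$, and be semistable somewhere on the segment. We claim that $E$ has a filtration with $\gamma'$-semistable quotients $Q_i$ for which $c_1(Q_i)/\rank Q_i-c_1(E)/\rank E$ lies in a fixed finite set. If $E$ is not $\gamma'$-semistable, apply Lemma~\ref{l:walls} at the last point where it is semistable. The claim follows by induction on the rank.

We may assume $\alpha=H_1\cdots H_{n-1}$ with the $H_i$ integral. Fix an ample divisor $H$ and put $\gamma_j=H^jH_{j+1}\cdots H_{n-1}$. The segment $[\gamma_{j-1},\gamma_j]$ lies in $\Omega_j\cdot\Amp$, where $\Omega_j=H^{j-1}H_{j+1}\cdots H_{n-1}$. Let $(F,Z)\in\cU_\alpha$. We show by induction on $j$ that $F$ has a filtration with $\gamma_j$-semistable quotients $Q_i$ whose classes $c_1(Q_i)$ lie in a fixed finite set. This is trivial for $j=0$. Given such a filtration for $j-1$, we have
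$$\sum_i\frac{\Delta(Q_i)\Omega_j}{\rank Q_i}=\Bigl(\sum_i\frac{c_1(Q_i)^2}{\rank Q_i}-c_1(\Lambda)^2+2c_2-2[Z]\Bigr)\Omega_j .$$
The right side is bounded above and the terms on the left are nonnegative. So the claim applies to each $Q_i$, which completes the induction.

The case $j=n-1$ and Theorem~\ref{t:quoted}(d) show that the sheaves $F$ are bounded. Then $c_2(F)$ takes finitely many values, so $Z$ has bounded degree and its components are bounded. Kernels of maps between members of bounded families are bounded \cite{Gr}. This covers the summands of $F$. It also covers each step of \eqref{e:realize}, where $m$ can be chosen uniformly because the nonzero sheaves $\mathcal Hom(E_{i-1},\cO_{\Sigma_i})$ are bounded.
\end{proof}

\section{Determinant line bundles and theta functions}\label{s:theta}

From now on a \emph{family} is a flat family $\cE$ of sheaves of type $v$ over a seminormal variety $B$. No semistability is assumed. We have $\det\cE=\delta\boxtimes\Lambda$, where $\delta=p_*(\det\cE\otimes\Lambda^{-1})$ and $p$ is the projection to $B$. For a perfect complex $P$ on $X$ put
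$$d(P)=\det Rp_*(\cE\otimes^LP),\qquad \lambda(P)=d(P)^{-r}\otimes\delta^{\chi(\cE_t\otimes^LP)} .$$
These line bundles commute with base change and are multiplicative in exact sequences \cite{KM}. For a point $x$ we have $d(\cO_x)\cong\delta$, so $\lambda(\cO_x)$ is trivial.

Let $\bH=(H_1,\dots,H_{n-1})$ be a tuple of very ample line bundles, and let $A_\bH=\bigoplus H^0(H_i)$. Each $s\in A_\bH$ has a Koszul complex $\Kos(s)$. Its terms do not depend on $s$, so neither do $d_\bH=d(\Kos(s))$ and $\lambda_\bH=\lambda(\Kos(s))$. Let $\wG$ be the free abelian group on all such tuples. Extending $\lambda_\bH$ and $[\bH]=H_1\cdots H_{n-1}$ linearly, we attach to each $b\in\wG$ a line bundle $\lambda_b$ and a class $[b]\in N_1$. If $B$ is a smooth projective curve, the Grothendieck--Riemann--Roch theorem gives
\begin{equation}\label{e:degree}
\deg\lambda_b=\bigl((\deg\delta)\,c_1(\Lambda)-r\,\mathrm{pr}_{X*}\mathrm{ch}_2(\cE)\bigr)\cdot[b].
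\end{equation}

\begin{lem}\label{l:modif}
Let $\cE$ be a family over a smooth curve, $o$ a point of the curve, and $E'\subset\cE_o$ a saturated subsheaf. Then $\cE'=\ker(\cE\to\cE_o/E')$ is a family, and the identity away from $o$ extends to an isomorphism
$$\lambda_b(\cE)=\lambda_b(\cE')\bigl((\xi(E')\cdot[b])\,o\bigr).$$
\end{lem}
\begin{proof}
The fibre $\cE'_o$ is an extension of $E'$ by $E''=\cE_o/E'$, so it has type $v$. Let $\chi,\chi',\chi''$ be the Euler characteristics of $\cE_o,E',E''$ tensored with $\Kos(s)$. Then $d_\bH(\cE)=d_\bH(\cE')(\chi''o)$ and $\delta(\cE)=\delta(\cE')(\rank(E'')\,o)$. Finally,
$$-r\chi''+\rank(E'')\chi=r\chi'-\rank(E')\chi=\xi(E')\cdot[\bH].\qedhere$$
\end{proof}

Let $E$ be torsion free and $F=E^{**}$. If $s$ has no zero on the support of $F/E$, then $E\otimes\Kos(s)\to F\otimes\Kos(s)$ is a quasi-isomorphism. It gives an isomorphism of lines $f_E(s)\colon d_\bH(E)\to d_\bH(F)$, which we regard as a rational function on $A_\bH$. The next lemma is Cayley's formula for the Chow form, compare \cite{KM}.

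\begin{lem}\label{l:chow}
The divisor of $f_E$ depends only on $Z(E)$, and it determines $Z(E)$.
\end{lem}
\begin{proof}
Let $I=\{(x,s):s(x)=0\}\subset X\times A_\bH$, with projections $q$ and $p$. The map $q$ is a vector bundle, and the universal Koszul complex resolves $\cO_I$. So the order of $f_E$ along a prime divisor is the alternating sum of the lengths of the sheaves $R^ip_*q^*(F/E)$ there. The support of $q^*(F/E)$ has dimension less than $\dim A_\bH$, so it is finite over the generic point of the divisor. Hence $\operatorname{div}f_E=p_*q^*Z(E)$.

Let $\Sigma\ne\Sigma'$ be irreducible of codimension two, and let $x\in\Sigma\setminus\Sigma'$. Vanishing at a second point imposes $n-1$ further conditions on $s$. So a general $s$ vanishing at $x$ has no other zero on $\Sigma\cup\Sigma'$. Therefore $p_*q^*\Sigma$ and $p_*q^*\Sigma'$ are positive multiples of distinct prime divisors.
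\end{proof}

Suppose that $E,E'\subset F$ have type $v$, the same double dual $F$ and the same cycle. Then $f_{E'}^{-1}f_E$ has no zeros or poles on the affine space $A_\bH$, so it is constant. Together with the equality $\det E=\det E'$, it gives isomorphisms
$$\iota\colon\lambda_b(E)\to\lambda_b(E'),\qquad b\in\wG,$$
which are multiplicative in $b$. The Hilbert polynomials of $E$ and $E'$ may differ.

\begin{defn}
An element $\sigma$ of $R_b$ assigns to every family a section of $\lambda_b$. The assignment must be compatible with base change and isomorphisms, and must satisfy $\iota(\sigma(E))=\sigma(E')$ for all $E,E'$ as above. The sum $R=\bigoplus_{b\in\wG}R_b$ is a graded ring.
\end{defn}

\begin{lem}\label{l:invariance}
Let $\alpha$ be rational. Let $E,E'$ be $\alpha$-semistable of type $v$, with $\widehat{\gr E}=\widehat{\gr E'}$ for some Jordan--H\"older filtrations. Then for $[b]\in\Q\alpha$ there are isomorphisms $\lambda_b(E)\cong\lambda_b(E')$, multiplicative in $b$, which take $\sigma(E)$ to $\sigma(E')$ for all $\sigma\in R_b$.
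\end{lem}
\begin{proof}
Let $E_1\subset E$ be saturated with $\xi(E_1)\cdot\alpha=0$. Modify the constant family over $\mathbb A^1$ along $E_1$ at the origin. The new special fibre is $E_1\oplus E/E_1$. By Lemma~\ref{l:modif} the bundle $\lambda_b$ is unchanged. The section $\sigma$ is unchanged away from the origin, hence everywhere. Repeating this, we pass from $E$ to $\gr E$ and from $E'$ to $\gr E'$. Now apply $\iota$.
\end{proof}

To produce elements of $R$ we use an algebraically closed field $k\supset\C$, which we enlarge when needed. The \emph{generic member} of a linear system over $k$ is the member whose coefficients are new independent variables. Outside the base locus, it meets properly every subvariety defined over $k$.

\begin{defn}
A smooth connected closed subvariety $V\subset X_k$ of positive dimension is \emph{admissible} if it meets properly every subvariety of $X$ defined over $\C$.
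\end{defn}

If $V$ is admissible of dimension at least two, so is the generic member of a very ample system on $V$. For admissible $V$, the morphism of schemes $V\to X$ is flat, by the dimension criterion for flatness of maps of regular local rings. So restriction to $V$ is exact, commutes with $\mathcal Hom$, and preserves torsion freeness and reflexivity. An admissible curve $C$ misses every codimension two subvariety of $X$, so $E|_C=E^{**}|_C$ is a vector bundle for torsion free $E$.

For a family over $B$ and a sheaf $P$ on $X_k$, the bundles $d(P)$ and $\lambda(P)$ live on $B_k$. Let $G$ be a bundle of rank $rm$ on an admissible curve $C$, with $\chi(E|_C\otimes G)=0$ for $E$ of type $v$. Then $\deg G=-m\chi(E|_C)$. Choose a common subsheaf of finite colength in $G$ and $\cO_C^{\oplus rm}$, and filter the two quotients by points. This gives an isomorphism $d(G)^{-1}\cong\lambda(\cO_C)^m$, natural in the derived restriction of the family to $C$.

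\begin{lem}\label{l:theta}
For every family there is a unique section $\theta_G$ of $\lambda(\cO_C)^m$ on $B_k$ whose value at each $t\in B(\C)$ is the theta function of $G$ at $\cE_t|_C$.
\end{lem}
\begin{proof}
Uniqueness holds because $B(\C)$ is dense in the reduced scheme $B_k$. Let $B^0\subset B_k$ be the open set where $Rp_*(\cE\otimes^LG)$ is locally a map of vector bundles in degrees $0$ and $1$. On $B^0$ the determinant of this map defines the section. It suffices to show that $B^0$ contains $B(\C)$ and all points of depth at most one.

Let $y\in B_k$ lie over the scheme point $t\in B$. The map $B_k\to B$ is flat, and its fibre $\Phi=\Spec(\kappa(t)\otimes_\C k)$ is regular. So the depth at $y$ is at least the codimension of $y$ in $\Phi$, and we may assume that this codimension is at most one. This case includes $B(\C)$.

The map $C\times_k\Phi\to X_{\kappa(t)}$ is flat. Hence it sends the points of the curve $C_y$ to points of codimension at most two, and its generic point to a point of codimension at most one. The torsion free sheaf $\cE_t$ has projective dimension at most one at the former points and is free at the latter. Its derived pullback to $C_y$ is thus locally a generically injective map of vector bundles, that is, a sheaf. So the fibre of $Rp_*(\cE\otimes^LG)$ at $y$ has cohomology only in degrees $0$ and $1$, and $y\in B^0$.
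\end{proof}

\begin{defn}
An admissible curve $C$ \emph{represents} $b\in\wG$ if there is an isomorphism $\lambda(\cO_C)\cong\lambda_b\otimes_\C k$, natural in the family, under which each $\iota$ becomes the identification given by $E|_C=F|_C=E'|_C$.
\end{defn}

In that case $\theta_G$ lies in $H^0(B,\lambda_{mb})\otimes_\C k$. Expand it in a basis of $k$ over $\C$. Since $\theta_G(E)$ depends only on $E|_C$, \emph{every coefficient of $\theta_G$ belongs to $R_{mb}$}. Theorem~\ref{t:quoted}(f) now gives the following.

\begin{cor}\label{c:nonvanishing}
If $C$ represents $b$ and $E|_C$ is semistable, then $\sigma(E)\ne0$ for some $\sigma\in R_{mb}$ with $m>0$.
\end{cor}

\begin{lem}\label{l:represent}
\textup{(i)} An admissible curve which is the zero scheme of some $s\in A_\bH\otimes k$ represents $\bH$.

\textup{(ii)} Let $C$ and $C_j$ be admissible curves on an admissible surface $S$, with $C$ linearly equivalent to $\sum a_jC_j$. If each $C_j$ represents $b_j$, then $C$ represents $\sum a_jb_j$.
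\end{lem}
\begin{proof}
(i) The complex $\Kos(s)$ resolves $\cO_C$, and the constant $f_{E'}^{-1}f_E$ may be evaluated at $s$.

(ii) In the Grothendieck group of $S$, the class $[\cO_C]-\sum a_j[\cO_{C_j}]$ has rank zero and trivial determinant. So it is an integral combination of points. Choose short exact sequences which express this relation. They give an isomorphism
$$\tau\colon\lambda(\cO_C)\cong\bigotimes\lambda(\cO_{C_j})^{a_j}.$$
It is natural for all perfect complexes on $B'\times_kS$ with determinant $\delta\boxtimes\Lambda$, where $B'$ is any $k$-scheme of finite type. We apply it to derived restrictions of families.

Let $E,E'\subset F$ be as in the definition of $\iota$. We must show that $\tau(E)=\tau(E')$ when both sheaves are identified with $F$ along the curves. By flatness, $F|_S$ is locally free, and its quotients by $E|_S$ and $E'|_S$ have the same finite length at each point. Their support misses the curves. By Theorem~\ref{t:quoted}(e), both quotients lie in one connected projective $k$-variety $B'$, a product of reduced punctual Quot schemes. Along the curves the universal kernel is the constant family $F$. So $\tau$ is a regular function on $B'$, and is constant.
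\end{proof}

\section{From semistable sheaves to the Uhlenbeck space}\label{s:space}

\begin{lem}\label{l:restrict}
Let $V$ be admissible of dimension $j\ge2$, with ample divisors $L_1,\dots,L_{j-1}$. Let $F,F'$ range over a bounded set of reflexive sheaves on $X$ whose restrictions to $V$ are $L_1\cdots L_{j-1}$-stable. For $m\gg0$ and every admissible $D\in|mL_1|$, the restrictions to $D$ are $L_2\cdots L_{j-1}$-stable, and $\Hom(F|_V,F'|_V)=\Hom(F|_D,F'|_D)$.
\end{lem}
\begin{proof}
Stability follows from Theorem~\ref{t:quoted}(c). The sheaves $\mathcal H=\mathcal Hom(F,F')|_V$ are reflexive and bounded. By the lemma of Enriques--Severi--Zariski, $H^i(V,\mathcal H(-D))=0$ for $i\le1$ and $m\gg0$, uniformly in $\mathcal H$. Finally $\mathcal H|_D=\mathcal Hom(F|_D,F'|_D)$ by flatness.
\end{proof}

\begin{prop}\label{p:theta}
Let $\alpha$ be rational. There are a tuple $\bH$ with $[\bH]\in\Q_{>0}\alpha$, an integer $m>0$ and $\sigma_0,\dots,\sigma_l\in R_{m\bH}$ such that, for sheaves of type $v$:
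\begin{enumerate}
\item[(i)] $E$ is $\alpha$-semistable if and only if some $\sigma_i(E)$ is nonzero;
\item[(ii)] two $\alpha$-semistable sheaves have the same image under $\Theta=[\sigma_0:\dots:\sigma_l]$ if and only if $\widehat{\gr E}=\widehat{\gr E'}$, for any choice of Jordan--H\"older filtrations.
\end{enumerate}
\end{prop}
\begin{proof}
Write a multiple of $\alpha$ as a product of ample divisors. Cut $X$ successively by the generic members of high multiples of these divisors, applying Lemma~\ref{l:restrict} at each step to the stable summands of Proposition~\ref{p:bounded}. We get a tuple $\bH$ and an admissible curve $C$, which is the zero scheme of the generic point $s$ of $A_\bH$. The sheaves $F$ occurring in $\cU_\alpha$ restrict to polystable bundles on $C$, and non-isomorphic ones stay non-isomorphic. It follows that $E$ is $\alpha$-semistable if and only if $E|_C$ is semistable.

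Choose bundles $G_i$ of rank $rm$ on $C$ as in Theorem~\ref{t:quoted}(f). By Proposition~\ref{p:bounded} and stratification, there is a family over a smooth variety $B_\alpha$ whose fibres realize all pairs in $\cU_\alpha$. Only finitely many coefficients of the $\theta_{G_i}$ are nonzero on $B_\alpha$. Let $\sigma_0,\dots,\sigma_l$ be a list of coefficients containing these. The other coefficients vanish on all semistable sheaves by Lemma~\ref{l:invariance}, and every coefficient vanishes on unstable sheaves. This proves (i). The ``if'' part of (ii) is Lemma~\ref{l:invariance}.

Suppose $\Theta(E)=\Theta(E')$. By Lemma~\ref{l:invariance} we may replace $E,E'$ by $\gr E,\gr E'$. There is a $\C$-linear isomorphism $c\colon\lambda_{m\bH}(E)\to\lambda_{m\bH}(E')$ taking each $\theta_{G_i}(E)$ to $\theta_{G_i}(E')$. So the polystable bundles $E|_C$ and $E'|_C$ are isomorphic, and we may identify $E^{**}$ with $E'^{**}$. The resulting equality $E|_C=E'|_C$ also takes each $\theta_{G_i}(E)$ to $\theta_{G_i}(E')$. One of these is nonzero, so the equality induces $c\otimes k$. It is also given by the value of $(f_{E'}^{-1}f_E)^{-rm}$ at the generic point $s$. This rational function is therefore constant, and $Z(E)=Z(E')$ by Lemma~\ref{l:chow}.
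\end{proof}

In particular $u_\alpha$ is well defined and semistability is open in families. By Proposition~\ref{p:cells} both facts hold for all $\alpha\in\cP$. The next lemma is Langton's theorem \cite{Lt}, for which the sections $\sigma_i$ give a short proof.

\begin{lem}\label{l:langton}
Let $\alpha$ be rational and let $B$ be a smooth connected curve. A family over a dense open subset of $B$ extends to $B$, after shrinking that subset. If a family over $B$ has one $\alpha$-semistable fibre, then finitely many modifications as in Lemma~\ref{l:modif}, each with $\xi(E')\cdot\alpha>0$, make all fibres $\alpha$-semistable.
\end{lem}
\begin{proof}
Over a dense open set, embed the family in a constant vector bundle with flat cokernel. Extend the cokernel using the Quot scheme and take the kernel. Its fibres are torsion free, and they have type $v$.

For the second statement, choose $\sigma_i$ which is not identically zero on $B$. Its zero divisor is effective for every family, and by Lemma~\ref{l:modif} each modification lowers its degree. So the process stops.
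\end{proof}

\begin{thm}\label{t:space}
For every $\alpha\in\cP$, the set $\cU_\alpha$ has a unique structure of seminormal projective variety for which $u_\alpha\colon B\to\cU_\alpha$ is a morphism for all families of $\alpha$-semistable sheaves. Moreover:
\begin{enumerate}
\item[(i)] every morphism from a smooth connected curve to $\cU_\alpha$ comes, after a finite cover, from such a family;
\item[(ii)] a map $f$ from an open set $U\subset\cU_\alpha$ to a variety is a morphism if $f\circ u_\alpha$ is one for all such families with image in $U$.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume that $\alpha$ is rational, and replace $B_\alpha$ by its semistable locus. By Proposition~\ref{p:theta}, $\Theta$ identifies $\cU_\alpha$ with the constructible set $\Theta(B_\alpha)\subset\PP^l$.

Let $g\colon B\to\PP^l$ be a morphism from a smooth connected curve which maps a dense open set into $\Theta(B_\alpha)$. After a finite cover, $g$ lifts to $B_\alpha$ on a dense open set. By Lemma~\ref{l:langton} the induced family extends to a semistable family on all of $B$. Its map $\Theta$ agrees with $g$ generically, hence everywhere. Thus $\Theta(B_\alpha)$ is closed. Give $\cU_\alpha$ the structure of its seminormalization. Then the maps $u_\alpha$ are morphisms and (i) holds.

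In (ii), the graph of $f$ is the image of an open subset of $B_\alpha$, so it is constructible. Now apply (i) and Lemma~\ref{l:criterion}. By (ii), the identity map to any other structure as in the theorem is a bijective morphism of projective varieties. It is an isomorphism by seminormality.
\end{proof}

Let $H$ be an ample divisor. Let $\cM_H$ be the seminormalized Gieseker moduli space of sheaves of type $v$ with a fixed Hilbert polynomial. It is a good quotient of the seminormalization of a locally closed subscheme of a Quot scheme. On that variety $u_{H^{n-1}}$ is an invariant morphism. So we obtain:

\begin{cor}\label{c:gieseker}
The map $E\mapsto u_{H^{n-1}}(E)$ is a morphism $\gamma_H\colon\cM_H\to\cU_{H^{n-1}}$.
\end{cor}

\begin{rk}\label{r:gauge}
Fix a smooth vector bundle of type $v$, and let $\overline{\mathcal N}_H\subset\cU_{H^{n-1}}$ be the closure of its stable holomorphic structures. It is the image under $\gamma_H$ of the corresponding closure in $\cM_H$. By \cite{Li} for rank two on surfaces, and by \cite{GSTW} in general, the latter closure, seminormalized, maps holomorphically onto the gauge theoretic compactification by the same formula. Two proper holomorphic surjections with the same fibres have targets with the same seminormalization. So, up to seminormalization, $\overline{\mathcal N}_H$ is the gauge theoretic compactification.
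\end{rk}

\section{Ample line bundles on the Uhlenbeck spaces}\label{s:ample}

The tuples $\bH$ of Proposition~\ref{p:theta} do not depend linearly on $\alpha$, and numerically equivalent tuples need not give isomorphic line bundles. To obtain a torus with character space $N_1$, we need enough sections for every $b$ whose class is a polarization.

Fix a rational $\alpha\in\cP$, and let $\sigma\in R_b$ with $[b]\in\Q\alpha$. By Lemma~\ref{l:invariance}, $\sigma$ has a well defined zero set in $\cU_\alpha$. This set is constructible, and it is closed by Theorem~\ref{t:space}(i). By Theorem~\ref{t:space}(ii), the ratio of two elements of $R_b$ is regular where the denominator is nonzero.

Say that $b$ \emph{descends} if, for each point of $\cU_\alpha$, there are $b'$ with $[b']\in\Q\alpha$ and elements $\sigma\in R_{b+b'}$, $\sigma'\in R_{b'}$ which are nonzero at that point. The quotients $\sigma/\sigma'$ are then local frames of a line bundle $L_b$ on $\cU_\alpha$. We have $u_\alpha^*L_b=\lambda_b$ for all semistable families, compatibly with $\iota$. The elements that descend form a group, on which $L_b$ is multiplicative.

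\begin{prop}\label{p:descent}
If $\zeta\in\wG$ and $[\zeta]=0$, then a positive multiple of $\zeta$ descends to a numerically trivial line bundle.
\end{prop}
\begin{proof}
Write $\zeta=\sum a_j\bH_j$, and write a multiple of $\alpha$ as $H_1\cdots H_{n-1}$ with the $H_i$ very ample. Choose successively generic complete intersection curves $C_j$ of type $\bH_j$. Fix a point $(F,Z)\in\cU_\alpha$, and let $F_i$ be the stable summands of $F$.

We first find an admissible surface $S=D_1\cap\dots\cap D_{n-2}$ containing all $C_j$, with $D_i\in|m_iH_i|$, on which all the summands are $H_{n-1}$-stable. For $n=2$ take $S=X_k$. For $n\ge3$ the $C_j$ are disjoint, so their union $C^*$ is smooth. Choose successively $m_i\gg0$, so that $I_{C^*}(m_iH_i)$ is globally generated, and let $D_i$ be the generic member containing $C^*$.

For $e\le n-2$, the intersection $D_1\cap\dots\cap D_e$ is connected, and it is smooth away from $C^*$ by Bertini's theorem. Along $C^*$, the differentials of the equations are general sections of globally generated twists of the conormal bundle, which has rank $n-1$. They become dependent in codimension $n-e\ge2$, hence nowhere on $C^*$. So the intersection is smooth. It is admissible, because $C^*$ lies in no divisor of $X$ and misses all subvarieties of $X$ of higher codimension. Lemma~\ref{l:restrict} gives the stability.

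Let $C_0$ be the intersection of $S$ with the generic member of $|m_{n-1}H_{n-1}|$, and put $L=C_0+\sum a_jC_j$. For $m_{n-1}\gg0$ the bundles $F_i|_{C_0}$ are stable and $L$ is ample on $S$. The $F_i|_S$ are also $L$-stable, by Lemma~\ref{l:finite} applied on $S$. Let $C$ be the generic member of $|aL|$ with $a\gg0$, so that the $F_i|_C$ are stable. Since $[\zeta]=0$, the classes of $C_0$ and $C$ in $N_1$ are both proportional to $\alpha$. Hence $F|_{C_0}$ and $F|_C$ are semistable.

By Lemma~\ref{l:represent}, $C_0$ represents $\bH'=(m_1H_1,\dots,m_{n-1}H_{n-1})$ and $C$ represents $a(\bH'+\zeta)$. Corollary~\ref{c:nonvanishing} gives, after taking powers, elements of $R_{q(\bH'+\zeta)}$ and $R_{q\bH'}$ which are nonzero at $(F,Z)$, for some $q>0$. By quasi-compactness, one $q$ serves for all points. So $q\zeta$ descends. By Theorem~\ref{t:space}(i) and \eqref{e:degree}, $L_{q\zeta}$ has degree zero on every curve.
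\end{proof}

\begin{thm}\label{t:ample}
Let $b\in\wG$ with $\alpha=[b]\in\cP$. For some $m>0$ there are finitely many elements of $R_{mb}$ whose common zeros are exactly the $\alpha$-unstable sheaves, and which embed $\cU_\alpha$ in a projective space.
\end{thm}
\begin{proof}
Let $\bH$ be as in Proposition~\ref{p:theta}. A multiple of $\bH$ descends to the pullback of $\cO(1)$ under a finite map, which is ample. A positive multiple of $b$ differs from a positive multiple of $\bH$ by an element of class zero. By Proposition~\ref{p:descent}, some $mb$ descends to an ample bundle $L_{mb}$, which we may take very ample.

Let $\sigma$ be a section of $L_{mb}$. For a family over $B$, define $\tilde\sigma$ to be $u_\alpha^*\sigma$ on the semistable locus and zero elsewhere. This rule is compatible with base change, isomorphisms and $\iota$. It remains to show that $\tilde\sigma$ is regular.

By Lemma~\ref{l:criterion}, applied to the total space of $\lambda_{mb}$, we may assume that $B$ is a smooth connected curve. If no fibre is semistable, then $\tilde\sigma=0$. Otherwise Lemmas~\ref{l:langton} and~\ref{l:modif} give a semistable family $\cE'$ with $\lambda_{mb}(\cE)=\lambda_{mb}(\cE')(D)$. Here $D$ is effective, and its support is the set of points where $\cE$ is unstable. So $\tilde\sigma$ is the image of the regular section $u_\alpha^*\sigma$ of $\lambda_{mb}(\cE')$.
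\end{proof}

\section{Canonical morphisms among the Uhlenbeck spaces}\label{s:main}

\begin{prop}\label{p:phi}
Let $\alpha\preceq\alpha_0$, and take graded sheaves with respect to $\alpha_0$. Then
$$\varphi_{\alpha,\alpha_0}(F,Z)=\bigl((\gr F)^{**},\,Z+Z(\gr F)\bigr)$$
defines a morphism $\cU_\alpha\to\cU_{\alpha_0}$, and $\varphi_{\alpha,\alpha_0}\circ u_\alpha=u_{\alpha_0}$.
\end{prop}
\begin{proof}
By \eqref{e:u}, the right side is $u_{\alpha_0}(E)$ for any $E$ with $\widehat E=(F,Z)$. A Jordan--H\"older filtration for $\alpha$ refines to one for $\alpha_0$, which gives the stated identity. Now apply Theorem~\ref{t:space}(ii).
\end{proof}

We recall some facts on torus quotients \cite{BH}. Let a torus $T$ act on an affine variety $Y$. For $y\in Y$, let $\cone(y)$ be the cone generated by the weights of the homogeneous functions which are nonzero at $y$. Only finitely many such cones occur. They are rational polyhedral, and they are preserved by finite equivariant maps. For a real character $\alpha$,
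$$Y^{ss}(\alpha)=\{y:\alpha\in\cone(y)\}.$$
This open set does not change when $\alpha$ is moved slightly inside the smallest rational affine subspace containing it. For rational $\alpha$ its good quotient is $\Proj\bigoplus_{m\ge0}\C[Y]_{m\alpha}$. The orbit of $y$ is closed in $Y^{ss}(\alpha)$ exactly when $\alpha$ is in the relative interior of $\cone(y)$. The Lie algebra of the stabilizer of $y$ is the annihilator of $\cone(y)$.

We now construct the master space. Choose tuples whose classes form a basis of $N_1$. They generate a subgroup $\Gamma\subset\wG$, which we identify with a lattice in $N_1$. Put $T=\Hom(\Gamma,\C^*)$.

Let $K\subset\cP$ be compact, and let $\Pi$ be the union of the cells of Proposition~\ref{p:cells}. Mark one rational point in each cell, and call the set of marked points $\cV$. For $\beta\in\cV$, Theorem~\ref{t:ample} gives a positive multiple $b_\beta\in\Gamma$ of $\beta$ and finitely many elements of $R_{b_\beta}$. Regard them as the coordinates of a vector space $W_\beta$, and let $T$ act on $W=\bigoplus W_\beta$ so that these coordinates have weight $b_\beta$.

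Let $E$ have type $v$. Bases of the lines $\lambda_b(E)$ for the generators $b$ of $\Gamma$ trivialize $\lambda_b(E)$ for all $b\in\Gamma$. The values of our sections then form a point of $W$. As the bases vary, this point runs through a $T$-orbit $O(E)$. Because of the isomorphisms $\iota$, the orbit depends only on $\widehat E$. Let $Y_0\subset W$ be the closure of the union of all $O(E)$, and let $Y$ be its seminormalization. The action lifts to $Y$, and we identify the points of $Y$ and $Y_0$.

\begin{lem}\label{l:ss}
For $\alpha\in\Pi$, we have $O(E)\subset Y^{ss}(\alpha)$ if and only if $E$ is $\alpha$-semistable.
\end{lem}
\begin{proof}
The cone of $O(E)$ is generated by those $\beta\in\cV$ for which $E$ is semistable. Semistability is a convex condition on the polarization, which gives one implication. Conversely, let $\cV(\alpha)$ be the set of marked points of a cell containing $\alpha$ and of its faces. It contains the vertices, so $\alpha$ is a combination of all points of $\cV(\alpha)$ with positive coefficients. An $\alpha$-semistable sheaf is semistable for each of them, by Proposition~\ref{p:cells}.
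\end{proof}

\begin{prop}\label{p:quotient}
For $\alpha\in\Pi$ there is a good quotient $\pi_\alpha\colon Y^{ss}(\alpha)\to\cU_\alpha$ which maps $O(E)$ to $u_\alpha(E)$.
\end{prop}
\begin{proof}
We can move $\alpha$ to a rational point of its cell without changing $Y^{ss}(\alpha)$. So let $\alpha$ be rational. All the weights $b_\beta$ are positive on an ample class, so $Q=Y_0^{ss}(\alpha)\git T$ is projective. For sufficiently divisible $m$ it is embedded by the monomials of weight $m\alpha\in\Gamma$. These monomials are elements of $R_{m\alpha}$. By Lemmas~\ref{l:ss} and~\ref{l:invariance} and Theorem~\ref{t:space}(ii), they define a morphism $\psi\colon\cU_\alpha\to Q$ which sends $u_\alpha(E)$ to the image of $O(E)$.

The orbits $O(E)$ contained in the open set $Y_0^{ss}(\alpha)$ are dense in it, and they come from $\alpha$-semistable sheaves. So $\psi$ is dominant, hence surjective.

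Suppose that $O(E)$ and $O(E')$ have the same image in $Q$. Write a multiple of $\alpha$ as $\sum_{\beta\in\cV(\alpha)}a_\beta b_\beta$ with positive integers $a_\beta$, and let $\beta_0$ be the marked point of the cell of $\alpha$. Choose linear forms $x_\beta$ on $W_\beta$ which vanish on neither orbit, and put $M=\prod x_\beta^{a_\beta}$. For every linear form $y$ on $W_{\beta_0}$, the polynomials $M$ and $My/x_{\beta_0}$ have the same weight, a multiple of $\alpha$. So $y/x_{\beta_0}$ takes the same value on the two orbits. By Theorem~\ref{t:ample}, $u_{\beta_0}(E)=u_{\beta_0}(E')$. As $\beta_0$ is equivalent to $\alpha$, the map $\psi$ is injective.

Thus $\cU_\alpha$ is the seminormalization of $Q$. The quotient $Y^{ss}(\alpha)\git T$ is seminormal and finite over $Q$. It is bijective over $Q$, since $Y^{ss}(\alpha)$ and $Y_0^{ss}(\alpha)$ have the same closed orbits. So it is also the seminormalization of $Q$.
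\end{proof}

\begin{prop}\label{p:orbits}
Let $\Pi'\subset\Pi$ be open in $N_1$. Then $\widehat E\mapsto O(E)$ is a bijection from the set of pairs $\bigcup_{\alpha\in\Pi'}\cU_\alpha$ onto the set of orbits in $\bigcup_{\alpha\in\Pi'}Y^{ss}(\alpha)$. For $\alpha\in\Pi'$, the pairs in $\cU_\alpha$ correspond to the closed orbits of $Y^{ss}(\alpha)$. If $F=\bigoplus F_i$ with the $F_i$ stable, then the Lie algebra of the stabilizer of the orbit of $(F,Z)$ is spanned by the classes $\xi(F_i)$.
\end{prop}
\begin{proof}
Let $(F,Z)\in\cU_\alpha$. The $F_i$ stay stable near $\alpha$. By Lemma~\ref{l:ss}, the cone of the orbit therefore agrees near $\alpha$ with the linear space $\bigcap\xi(F_i)^\perp$. This gives the stabilizer, and shows that the orbit is closed in $Y^{ss}(\alpha)$. Each fibre of $\pi_\alpha$ contains just one closed orbit, so all closed orbits arise in this way.

Any orbit in $Y^{ss}(\alpha)$ is closed in $Y^{ss}(\alpha')$ for $\alpha'$ in the relative interior of its cone, and we can take $\alpha'\in\Pi'$. This proves surjectivity.

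Suppose that $(F,Z)\in\cU_\alpha$ and $(F',Z')\in\cU_{\alpha'}$ have the same orbit. Then $F'$ is semistable on a neighbourhood of $\alpha$ in the linear span of the cone, and this span contains $\alpha'$. For each term of a Jordan--H\"older filtration of $F'$ for $\alpha$, the class $\xi$ is nonpositive on that neighbourhood and zero at $\alpha$. So $\xi\cdot\alpha'=0$. A saturated subsheaf of the same slope in a polystable reflexive sheaf is a direct summand. Hence $F'$ is $\alpha$-polystable, and applying $\pi_\alpha$ gives $(F,Z)=(F',Z')$.
\end{proof}

Putting these results together, we obtain the full form of the Main Theorem.

\begin{thm}\label{t:main}
Let $X$ be a smooth connected complex projective variety of dimension $n\ge2$, let $v$ be any type, and let $K\subset\cP$ be compact. With $Y$ and $T$ as above, the following hold for all $\alpha,\alpha_0\in K$.
\begin{enumerate}
\item[(i)] $\cU_\alpha=Y^{ss}(\alpha)\git T$, and $Y^{ss}(\alpha)$ is the union of the orbits $O(E)$ of the $\alpha$-semistable sheaves. The orbits and their stabilizers are as in Proposition~\ref{p:orbits}.
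\item[(ii)] $\alpha\preceq\alpha_0$ if and only if $Y^{ss}(\alpha)\subset Y^{ss}(\alpha_0)$. In that case the inclusion induces $\varphi_{\alpha,\alpha_0}$. In particular these morphisms are compatible with composition.
\item[(iii)] If $\alpha\preceq\alpha_0$, the pairs $(F,Z)\in\cU_{\alpha_0}$ for which $F$ is $\alpha$-semistable form an open set, and $\varphi_{\alpha,\alpha_0}$ is an isomorphism over it.
\item[(iv)] Let $\alpha_0$ and $\eta\in N_1$ be rational, and put $\alpha_\pm=\alpha_0\pm\varepsilon\eta$ with $0<\varepsilon\ll1$. There is a $\Z$-graded sheaf of algebras $\cA$ of finite type on $\cU_{\alpha_0}$, with $\cA_0=\cO$, such that
$$\cU_{\alpha_+}=\Proj_{\cU_{\alpha_0}}\bigoplus_{m\ge0}\cA_m,\qquad\cU_{\alpha_-}=\Proj_{\cU_{\alpha_0}}\bigoplus_{m\ge0}\cA_{-m}.$$
\item[(v)] If $\alpha=H^{n-1}\preceq\alpha_0=H_0^{n-1}$ for ample divisors $H$ and $H_0$, then the diagram
$$\begin{matrix}
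\cM_H&\dashrightarrow&\cM_{H_0}\\
{\scriptstyle\gamma_H}\big\downarrow&&\big\downarrow{\scriptstyle\gamma_{H_0}}\\
\cU_\alpha&\stackrel{\varphi}{\longrightarrow}&\cU_{\alpha_0}
\end{matrix}$$
commutes, where the upper arrow is the identity on sheaves which are Gieseker semistable for both divisors.
\end{enumerate}
\end{thm}
\begin{proof}
The set $K$ lies in the interior of $\Pi$. So (i) follows from Lemma~\ref{l:ss} and Propositions~\ref{p:quotient} and~\ref{p:orbits}. Part (ii) follows from (i), Lemma~\ref{l:ss} and the identity $\varphi\circ u_\alpha=u_{\alpha_0}$. The same identity gives (v).

(iii) The set $Y^{ss}(\alpha_0)\setminus Y^{ss}(\alpha)$ is closed and invariant in $Y^{ss}(\alpha_0)$, so its image in $\cU_{\alpha_0}$ is closed. A fibre of $\pi_{\alpha_0}$ meets this set exactly when its closed orbit does, that is, when $F$ is not $\alpha$-semistable. Over the complement of the image, the two semistable sets coincide, and so do their quotients.

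(iv) We may assume $\eta\in\Gamma$. Let $\cA_m$ be the part of weight $m\eta$ in $\pi_{\alpha_0*}\cO$. Local sections of $\pi_{\alpha_0*}\cO$ are obtained by inverting functions whose weight is a multiple of $\alpha_0$. So the weights of those which are nonzero at $y\in Y^{ss}(\alpha_0)$ generate $\cone(y)+\R\alpha_0$. For small $\varepsilon$, this cone contains $\pm\eta$ if and only if $\alpha_\pm\in\cone(y)$. Also $Y^{ss}(\alpha_\pm)\subset Y^{ss}(\alpha_0)$. Hence $Y^{ss}(\alpha_\pm)$ is the semistable set of the character $\pm\eta$ relative to the affine morphism $\pi_{\alpha_0}$. Its quotient is the stated $\Proj$, and Proposition~\ref{p:quotient} identifies it with $\cU_{\alpha_\pm}$.
\end{proof}

Every cell contains rational classes, so (iv) describes the crossing of every wall. This includes the walls in $\Amp$ which contain no rational divisor class.

\begin{rk}
In the situation of (v), suppose that $H_0$-stable bundles are dense among the $H$-stable ones. Then $\varphi$ maps $\overline{\mathcal N}_H$ to $\overline{\mathcal N}_{H_0}$. For rank two on a surface this is the map of \cite[\S7]{HL}, now obtained without conditions on $p_g$, $q$, $c_1$ or the singularities of the Gieseker spaces. We use seminormal structures throughout. The passage from continuity to algebraicity in \cite[\S7]{HL} requires the same convention, as the inverse of the normalization of a cusp shows.
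\end{rk}

\begin{rk}\label{r:sharp}
The compact set $K$ cannot be replaced by $\cP$. Let $X$ be the square of an elliptic curve, with fibre classes $f_1,f_2$, and let $L=\cO(f_1-f_2)$. For $g\in SL_2(\Z)$ the bundle $g^*(L\oplus L^{-1})$ has type $(2,\cO_X,2)$. It is semistable exactly on the hyperplane $(g^*L)^\perp$, which contains the ample class $g^*(f_1+f_2)$. There are infinitely many such hyperplanes, hence infinitely many inequivalent polarizations. A torus action on an affine variety has only finitely many semistable sets, so (ii) would fail.
\end{rk}

\end{document}
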